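\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Stochastic block model with many blocks:\\ the critical scaling limit below six dimensions}
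\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the critical stochastic block model whose blocks lie on a $d$-dimensional torus and interact over a finite range. This family includes spread-out percolation. For every $d\le5$, on tori whose side is comparable to the correlation length, we prove that the rescaled components converge at each point of the critical window as the number of vertices within range of a given vertex tends to infinity. The limit is universal, and it retains the geometry of the torus. On $\Z^d$ we prove convergence of the cluster volume distribution, and we show that its limit is not the branching one. Interacting limits were previously known for $d\le3$, through a martingale problem which loses its meaning in dimensions four and five.

The proof starts from the random field encoding of block models due to Clancy, Konarovskyi and Limic. The encoding yields exact martingale identities. These imply that connection probabilities are almost invariant under a flow which increases the range of the edges while thinning the vertices.
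\end{abstract}

\tableofcontents

\section{Introduction}

The Erd\H os--R\'enyi graph on $V$ vertices has a critical window of relative width $V^{-1/3}$, in which the largest components have order $V^{2/3}$. Aldous \cite{Aldous} identified their scaling limit, and Aldous and Limic \cite{AL} found the corresponding limits for rank-one graphs with vertex weights. Both proofs encode the components by the excursions of a real-valued process.

A basic question is which new limits arise when the expected adjacency matrix is far from rank one. Konarovskyi and Limic \cite{KL} found one in the stochastic block model (SBM) with finitely many weakly coupled blocks. With such limits in view, Clancy, Konarovskyi and Limic \cite{CKL} encoded block models by the first hitting times of a random field with one time coordinate per block. In the regimes considered in these works, only boundedly many eigenvalues of the expected adjacency matrix lie at distance $O(V^{-1/3})$ from the critical value.

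Here we treat a regime in which infinitely many eigenvalues are visible on that scale. Place the blocks on a discrete torus of side $m$, and let blocks interact up to distance of order $R$. The top eigenvalues are then close to $1-c|q|^2R^2/m^2$, $q\in\Z^d$, and the regime of interest is $R^2/m^2\asymp V^{-1/3}$. If $N$ is the number of vertices within range of a given vertex, this condition reads $(m/R)^{6-d}\asymp N$. For large $N$ it describes a torus much larger than the range exactly when $d<6$. A large component then has a nontrivial spatial profile, and it also feels the depletion of the vertices around it.

We prove that a universal scaling limit exists in all these dimensions. For $d\le3$, depletion can be expressed through the local time of a superprocess \cite{Lalley,LZ}. For $d=4,5$ that local time does not exist, and the natural depletion term diverges on the scale of the window. We construct the limit without writing an equation for it, by comparing discrete models with one another.

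\section{Model and Results}

\subsection{Block models on a torus}

Throughout, $1\le d\le5$. For $\Lambda,R\ge1$, a probability distribution $D$ on $\Z^d$ is \emph{$(\Lambda,R)$-admissible} if it is invariant under permutations and sign changes of the coordinates, and
\begin{equation}\label{eq:adm}
\Lambda^{-1}R^{-d}\,1_{\{|x|\le R\}}\le D(x)\le\Lambda R^{-d}\,1_{\{|x|\le\Lambda R\}} .
\end{equation}
The graph $\mathcal G(m,n,D,p)$ has a block of $n$ vertices at each point of $(\Z/m\Z)^d$. Two vertices in blocks $x$ and $y$ are joined with probability $1-\exp(-pD(x-y)/n)$, independently over pairs. This is the model of \cite{CKL} with unit weights and connection matrix $pD(x-y)/n$. We write $m=\infty$ when the blocks are indexed by $\Z^d$. Put
\begin{equation}\label{eq:scales}
N=nR^d,\qquad b=\frac1{2d}\sum_x|x|^2D(x),\qquad \eps=\big(nb^{d/2}\big)^{-2/(6-d)},\qquad \xi=\sqrt{b/\eps}.
\end{equation}
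Then $\eps\asymp N^{-2/(6-d)}$ and $n\xi^d=\eps^{-3}$. The number $\eps$ will be the width of the window, and $\xi$ the correlation length inside it.

An \emph{admissible sequence} is a sequence of parameters $(m,n,R,D)$ such that \eqref{eq:adm} holds with a fixed $\Lambda$, and $N\to\infty$. No other relation between $n$ and $R$ is assumed.

\subsection{The scaling limit of the components}

To a component $\cC$ we associate the measure on the unit torus $\R^d/\Z^d$ which has mass $\eps^2$ at $x/m$ for each vertex of $\cC$ in block $x$. Let $\mathbf X_N(p)$ be the multiset of these measures.

Let $\mathcal X$ be the space of countable multisets $\{x_i\}$ of nonzero finite measures on the unit torus whose total masses satisfy $\sum_i|x_i|^2<\infty$. Convergence in $\mathcal X$ means weak convergence of $\sum_i|x_i|^2\delta_{x_i}$, viewed as a finite measure on the space of nonzero finite measures. It implies $\ell^2$ convergence of the ordered masses. The following is our main result.

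\begin{theorem}\label{thm:main}
Let $d\le5$ and $\ell\in(0,\infty)$. There are random elements $\mathbf X^{d,\ell}(\lambda)$, $\lambda\in\R$, of $\mathcal X$ with the following property. For every admissible sequence with $m/\xi\to\ell$ there are numbers $p_N$ such that
\[
\mathbf X_N(p_N+\lambda\eps)\ \overset{d}{\longrightarrow}\ \mathbf X^{d,\ell}(\lambda)\qquad\text{for every }\lambda\in\R .
\]
One can take
\begin{equation}\label{eq:centre}
p_N=1\ \ (d\le3),\qquad p_N=1+O\Big(\frac{\log N}N\Big)\ \ (d=4),\qquad p_N=1+O\Big(\frac1N\Big)\ \ (d=5).
\end{equation}
\end{theorem}

If only the top eigenvalue mattered, each limiting component would be a multiple of Lebesgue measure. The next result shows that at parameter $\lambda\ll0$ the components occupy of order $|\lambda|^{d/2}$ Fourier modes. For $q\in\Z^d$ let
\[
\Sigma(\lambda,q)=\E\sum_{x\in\mathbf X^{d,\ell}(\lambda)}\Big|\int e^{2\pi iq\cdot y}\,x(dy)\Big|^2 .
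\]

\begin{proposition}\label{prop:rank}
There is $C=C(d,\ell)$ such that, for all $\lambda\le-C$, we have $C^{-1}\le|\lambda|\,\Sigma(\lambda,0)\le C$ and
\[
\Sigma(\lambda,q)\ge\tfrac12\Sigma(\lambda,0)\ \text{ if }|q|^2\le|\lambda|/C,\qquad
\Sigma(\lambda,q)\le\tfrac12\Sigma(\lambda,0)\ \text{ if }|q|^2\ge C|\lambda| .
\]
\end{proposition}

\subsection{Infinite volume}

Write $\cC(o)$ for the component of a fixed vertex $o$ in block $0$.

\begin{theorem}\label{thm:Zd}
Let $d\le5$. There is a function $\Theta_d$ on $\R\times(0,\infty)$ such that, for every admissible sequence with $m=\infty$, there are numbers $p_N$ as in \eqref{eq:centre} for which
\[
\eps^{-1}\,\E_{p_N+\lambda\eps}\Big[1-e^{-h\eps^2|\cC(o)|}\Big]\longrightarrow\Theta_d(\lambda,h)\qquad\text{for all }\lambda\in\R,\ h>0 .
\]
The function $\Theta_d$ is real analytic in $\lambda$. There is no $\lambda_c\in\R$ for which it coincides with
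\begin{equation}\label{eq:meanfield}
\lambda-\lambda_c+\sqrt{(\lambda-\lambda_c)^2+2h}.
\end{equation}
\end{theorem}

Formula \eqref{eq:meanfield} is what the same scaling gives for a Poisson branching process. So the interaction between distant parts of a cluster survives in the limit, and cannot be absorbed into a shift of the critical point.

\subsection{Comments on the results}

Two special cases are worth recording. If $R=1$ and $n\to\infty$, we have the SBM with nearest-neighbour interaction between blocks, and $\xi\asymp n^{1/(6-d)}$. If $n=1$ and $D$ is uniform on a cube of radius $R\to\infty$, we have spread-out bond percolation \cite{HS}, with $\eps\asymp R^{-2d/(6-d)}$ and $\xi\asymp R^{6/(6-d)}$. The two models have the same limit.

For $d=4$ and $d=5$ the window has width of order $N^{-1}$ and $N^{-2}$ respectively, so \eqref{eq:centre} does not locate it. We locate it implicitly, by requiring the expected cluster size to be a small fixed multiple of $1/\eps$.

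\section{Discussion}

\subsection{Past and related work}

Scaling limits for boundedly many blocks were obtained in \cite{KL} and by Clancy \cite{Clancy}. For graphs converging to an $L^3$ graphon, Baslingker, Bhamidi, Broutin, Sen and Wang \cite{BBBSW} showed, under regularity assumptions, that the limit is the Erd\H os--R\'enyi one. In high dimensions, Blanc-Renaudie and Hutchcroft \cite{BH} proved that critical clusters on $\Z^d$ have super-Brownian limits.

The closest earlier results concern spatial SIR epidemics. For the nearest-neighbour block model, Lalley \cite{Lalley} ($d=1$) and Lalley and Zheng \cite{LZ} ($d=2,3$) proved that the epidemic converges to a super-Brownian motion killed at the rate of its own local time. Lalley, Perkins and Zheng \cite{LPZ} studied the phase transition of this process. For $d\le3$ our contribution is therefore the convergence of the whole collection of components, for all admissible sequences. For $d\ge4$, Hong \cite{Hong} proved that a long-range SIR epidemic converges to super-Brownian motion with a constant drift. His time scales are $N/\log N$ for $d=4$ and $N$ for $d=5$. They are shorter than $1/\eps$, and on them distant relatives do not interact. To our knowledge no interacting limit was previously known in these two dimensions.

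In physics, percolation is described by a cubic field theory \cite{HLHD}, which is super-renormalizable exactly when $d<6$. Our theorems are the percolation counterpart of the convergence of Ising--Kac models to the $\Phi^4_2$ and $\Phi^4_3$ theories \cite{MW,GMW}. The methods are different.

Several ingredients are borrowed. The first-passage description of a cluster is that of \cite{CKL}, which builds on Chaumont and Marolleau \cite{CM}; in epidemic theory it goes back to Sellke \cite{Sellke}. Differentiating with respect to a cutoff is the idea of Polchinski \cite{Pol}. Combining equations of motion with correlation inequalities is in the spirit of Brydges, Fr\"ohlich and Sokal \cite{BFS}. Section~\ref{sec:two} rests on the differential inequalities of Aizenman and Newman \cite{AN}. Duminil-Copin, Markar, Panis and Slade \cite{DMPS} use inequalities of this type to obtain mean-field bounds above the upper critical dimension. We give a short Fourier argument which reaches the edge of the window below it.

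\subsection{Future work}

We prove convergence for each fixed $\lambda$, and not jointly in $\lambda$. We expect the joint limit to be a spatial multiplicative coalescent, in which two components merge at the rate of their mutual intersection local time. We do not treat vertex weights or graph distances. Nor do we address the behaviour of the limit at large scales, which should be that of short-range percolation.

Section~\ref{sec:two} bounds the two-point function. Section~\ref{sec:field} derives martingale identities from the field encoding. Section~\ref{sec:red} uses them to simplify expectations of polynomials in the clusters. Section~\ref{sec:flow} proves the key estimate, Proposition~\ref{prop:flow}, which compares models with different ranges. The main results are deduced in Section~\ref{sec:proofs}.

\section{The two-point function}\label{sec:two}

\subsection{Notation}

The proofs need a larger family of models. Let $s\in(0,1]$. Each vertex is \emph{retained} with probability $s$, and two retained vertices in blocks $x,y$ are joined with probability $1-\exp(-pD(x-y)/(ns))$. Define $N,\eps,\xi$ by \eqref{eq:scales} with $ns$ in place of $n$. Until Section~\ref{sec:proofs} we assume that $m$ is finite, that $\ell:=m/\xi\ge1/\Lambda$, and that $N$ is large.

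We measure lengths in units of $R$. Thus $\Gamma=R^{-1}\Z^d$, and the position $x_v$ of a vertex $v$ lies in $\T=\Gamma/(m/R)\Z^d$. The measure $dx$ gives mass $R^{-d}$ to each point. We identify a function $f$ with the measure $f\,dx$, and in convolutions we write $1$ for the unit mass at $0$. Measures on $\Gamma$ act on $\T$ by periodization. On $\T$, $|x|$ is the distance to $0$.

In these units the distribution $D$ has a bounded density supported in $\{|x|\le\Lambda\}$, and the edge $uv$ has rate $pD(x_u-x_v)/N$. Moreover
\[
\sum_vs\,\delta_{x_v}=N\,dx,\qquad N|\T|=\ell^d\eps^{-3},
\]
and the side of $\T$ has order $\ell\eps^{-1/2}$. Admissibility gives the usual estimate
\[
\Delta(k):=1-\hat D(k)\asymp|k|^2\wedge1,\qquad k\in[-\pi R,\pi R]^d .
\]
Let $Q$ be the indicator of $[-\Lambda-1,\Lambda+1]^d$, so that $D\lesssim Q\lesssim Q*Q$.

Let $\delta>0$ be a small absolute constant. The symbol $\lesssim$ hides constants which depend on $d,\Lambda,\delta$, but not on $N$ or $\ell$. We write $X\lessapprox Y$ if $X\lesssim N^{C\delta}Y$ for an absolute constant $C$ which does not depend on $\delta$. Only finitely many such constants occur, and $\delta$ is chosen small in terms of them and of the absolute constant $\kappa$ of Lemma~\ref{lem:marginal}. Put
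\[
B=N^\delta\max(1,N\eps),\qquad\beta=B/N .
\]
Since $d\le5$,
\begin{equation}\label{eq:beta}
\eps\le\beta\lesssim N^\delta\eps^{1/2},\qquad \eps\lesssim N^{-2/5}.
\end{equation}

Let $t(u,v)$ be the probability that $v\in\cC(u)$, given that $u$ is retained. Set
\[
\tau=\sum_vt(o,v)\,\delta_{x_v},\qquad\chi=\tau(\T),\qquad\sigma=Q*\tau .
\]
We have $0\le\hat\tau\le\chi$, because
\begin{equation}\label{eq:posdef}
N|\T|\,\hat\tau(k)=\E\sum_{\cC}\Big|\sum_{v\in\cC}e^{ik\cdot x_v}\Big|^2 .
\end{equation}
We use the BK inequality \cite{BK} and the resulting tree-graph bounds \cite{AN}. The latter bound the probability that given vertices lie in $\cC(u)$ by the sum, over binary trees joining $u$ to them and over the locations of the branch points, of the product of $t$ along the edges. They remain valid for $s<1$, since each path of the tree can be charged with its edges and with its vertices other than the first.

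\begin{proposition}\label{prop:two}
Let $c_*>0$ be small enough in terms of $d,\Lambda,\delta$. For large $N$ there is a unique $p_0\in[\frac12,2]$ with $\chi(p_0)=c_*/\eps$, and the following hold for $p\le p_0$.
\begin{enumerate}
\item[(i)] $\chi^2/2\le\partial_p\chi\le\chi^2$.
\item[(ii)] $\chi-\hat\tau(k)\lesssim\chi^2\Delta(k)$ and $\int|x|^2d\tau\lesssim\chi^2$. Also $\hat\tau(k)\le\chi/2$ whenever $\chi\Delta(k)$ exceeds a constant.
\item[(iii)] $\|\sigma\|_2^2\lesssim B$. If $d=5$, $L\ge1$, and $\varphi\ge0$ satisfies $\|\varphi\|_1\lesssim1$ and $\|\varphi\|_2^2\lesssim L^{-5}$, then $\|\varphi*\sigma\|_2^2\lesssim B/L$.
\item[(iv)] The number $\theta:=p_0-1$ is $O(\eps)$ for $d\le3$, $O(N^{-1}\log N)$ for $d=4$, and $O(N^{-1})$ for $d=5$. In particular $|\theta|\lesssim\beta$.
\end{enumerate}
\end{proposition}

After this section $c_*$ is fixed, and constants may depend on it.

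\subsection{A differential inequality}

\begin{lemma}\label{lem:AN}
For $p\le2$ we have $\partial_p\tau=\tau*D*\tau-Z$, where
\[
0\le Z\le\tau*H*\tau,\qquad H(dx)=\frac CN\,(\tau*D*\tau)(x)\,\big(\delta_0(dx)+\sigma(x)\,dx\big).
\]
\end{lemma}

\begin{proof}
By Russo's formula,
\[
\partial_pt(o,y)=\frac1N\sum_{u,v}D(x_u-x_v)\,\p\big(u\in\cC(o),\ v\notin\cC(o),\ v\text{ retained},\ y\in\cC(v)\big),
\]
where $o$ is conditioned to be retained. Condition on $\cC=\cC(o)$, and put $T_z=\frac pN\sum_{z'\in\cC}D(x_z-x_{z'})$. Vertices $z\notin\cC$ are retained independently, with probabilities between $se^{-T_z}$ and $s$, and the edges between them are unconditioned. Hence the conditional probability that $v\notin\cC$ is retained and connected to $y$ is at most $s\,t(v,y)$. This gives $Z\ge0$.

For a lower bound, take an independent copy of the graph. Delete $\cC$ from it, and delete every other vertex $z$ with probability $T_z\wedge1$. The connection from $v$ to $y$ is lost only if some deleted vertex lies on an open self-avoiding path between them. By BK, the loss is at most
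\[
\sum_z\big(1_{\{z\in\cC\}}+T_z\big)\,s\,t(v,z)\,t(z,y).
\]
Decomposing at the last edge gives $t(w,z)\lesssim\sigma(x_z-x_w)/N$ for $z\ne w$. So the tree-graph bound yields
\[
\E\big[1_{\{u\in\cC\}}(1_{\{z\in\cC\}}+T_z)\big]\lesssim\sum_wt(o,w)\,t(w,u)\Big(1_{\{z=w\}}+\frac{\sigma(x_z-x_w)}N\Big).
\]
Finally, $\sum_{u,v}t(w,u)D(x_u-x_v)t(v,z)=(\tau*D*\tau)(x_z-x_w)$. Summing over $w$ and $z$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}

Put $\mathsf h=\int(1+|x|^2/\chi)\,dH$. Fix $\eta>0$ small in terms of $d,\Lambda,\delta$, and then $\eta'>0$ small in terms of $\eta$. Suppose that on an interval $[0,p_1]\subset[0,2]$ we have
\begin{equation}\label{eq:boot}
\chi\le c_*/\eps,\qquad\mathsf h\le\eta',\qquad\int_0^{p_1}\chi\mathsf h\,dp\le\eta' .
\end{equation}
We will prove (i)--(iii) on this interval, together with
\begin{equation}\label{eq:h}
\mathsf h\lesssim\chi^{3-d/2}/N .
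\end{equation}
The constants may depend on $\eta$, but not on $\eta'$ or on $c_*\le1$. Claim (i) is immediate, because $\hat Z(0)\le\chi^2\mathsf h$. It implies $p_1<2$, and $p\ge\frac12$ whenever $\chi\ge2$.

\emph{Step 1: the frequencies at which $\hat\tau$ is large.} Fix $k$, and let $y=1/\hat\tau(k)-1/\chi\ge0$. Up to the first $p$ at which $\hat\tau(k)=\eta\chi$, we have
\[
\partial_py=\Delta+\frac{\hat Z(k)}{\hat\tau(k)^2}-\frac{\hat Z(0)}{\chi^2}.
\]
Since $1-\cos\ge0$ and $\chi-\hat\tau(k)\le\chi^2y$,
\[
0\le\hat Z(0)-\hat Z(k)\le\big(\chi^2-\hat\tau(k)^2\big)\hat H(0)+\chi^2\big(\hat H(0)-\hat H(k)\big)\lesssim\chi^3\mathsf h\,(y+\Delta).
\]
Also $\hat Z(0)(\hat\tau(k)^{-2}-\chi^{-2})\lesssim\chi\mathsf hy$. Therefore $|\partial_py-\Delta|\lesssim\chi\mathsf h(y+\Delta)$. As $y=0$ at $p=0$, Gronwall's lemma and \eqref{eq:boot} give
\begin{equation}\label{eq:y}
|y-p\Delta|\le\Delta/4 .
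\end{equation}
The ratio $\varrho=\hat\tau(k)/\chi$ satisfies $\partial_p\varrho\le\chi(\varrho^2-\varrho+2\mathsf h)$, which is negative when $\varrho=\eta$. So once $\varrho$ reaches $\eta$ it stays below $\eta$, and \eqref{eq:y} holds whenever $\varrho\ge\eta$.

If $\varrho\ge\eta$ and $p\ge\frac12$, then $\Delta/4\le y\le1/(\eta\chi)$. This proves the last claim in (ii). If $\varrho\ge\eta$, then $\chi-\hat\tau\le\chi^2y\lesssim\chi^2\Delta$. If $\varrho<\eta$, then \eqref{eq:y} at the time when $\varrho=\eta$ shows that $\chi\Delta\gtrsim1$, so the same bound holds. Taking for $k$ the smallest nonzero frequency in each coordinate direction gives $\int|x|^2d\tau\lesssim\chi^2$. This proves (ii).

Write $\int dk$ for $|\T|^{-1}\sum_k$. The side of $\T$ is at least of order $\sqrt\chi$. So there is a constant $\chi_0$ such that
\begin{equation}\label{eq:large}
\int1_{\{\hat\tau(k)>\eta\chi\}}\,dk\lesssim\chi^{-d/2}\qquad\text{whenever }\chi\ge\chi_0 .
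\end{equation}

\emph{Step 2: three growth estimates.} Use $u=\log\chi$ as the variable, noting that $du/dp\ge\chi/2$. Let $\varphi\ge0$, and define
\[
\nabla=(Q*Q*\tau*\tau*\tau)(0)=\int\hat Q^2\hat\tau^3\,dk,\qquad f=Q*\big((1+|x|^2)\tau\big).
\]
We have $\partial_p\tau\le\tau*D*\tau$ pointwise, and hence $\partial_pf\le C_0\,f*D*\tau$ with $C_0=C_0(\Lambda)$. Apply these inequalities, pass to Fourier space, and split the integral according to whether $\hat\tau\le\eta\chi$. By \eqref{eq:large}, for $\chi\ge\chi_0$,
\begin{align*}
\frac d{du}\|\varphi*\tau\|_2^2&\le4\eta\,\|\varphi*\tau\|_2^2+C\chi^2\min\big(\chi^{-d/2}\|\varphi\|_1^2,\ \|\varphi\|_2^2\big),\\
\frac d{du}\nabla&\le6\eta\,\nabla+C\chi^{3-d/2},\\
\frac d{du}\|f\|_2&\le2C_0\eta\,\|f\|_2+C\chi^{2-d/4}.
\end{align*}
The last line uses $\|f\|_1\lesssim\chi^2$. For $\chi\le\chi_0$ we trivially have $\|\varphi*\tau\|_2\lesssim\|\varphi\|_2$ and $\nabla+\|f\|_2\lesssim1$.

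The exponents $3-d/2$ and $2-d/4$ are at least $\frac12$. So for small $\eta$ the last two inequalities give
\begin{equation}\label{eq:tri}
\nabla\lesssim\chi^{3-d/2},\qquad\big\||x|^2\sigma\big\|_2\lesssim\|f\|_2\lesssim\chi^{2-d/4}.
\end{equation}
The first one gives
\[
\|\varphi*\tau\|_2^2\lesssim\chi^{5\eta}\sup_{1\le z\le\chi}z^2\min\big(z^{-d/2}\|\varphi\|_1^2,\ \|\varphi\|_2^2\big).
\]
We have $\chi^{5\eta}\lesssim N^\delta$, $\eps^{d/2-2}\asymp N\eps$, and $\min(z^{-1/2},z^2L^{-5})\le1/L$. Applying the bound to $Q$ and to $\varphi*Q$ proves (iii).

\emph{Step 3: closing the argument.} Since $\tau\ge\delta_0$, we have $H(\T)\lesssim\nabla/N$. By Cauchy--Schwarz and \eqref{eq:tri},
\[
N\int|x|^2dH\lesssim\big\||x|^2\sigma\big\|_2\,\|Q*\tau*\tau\|_2\lesssim\chi^{2-d/4}(\chi\nabla)^{1/2}\lesssim\chi^{4-d/2}.
\]
This proves \eqref{eq:h}. Together with (i), it bounds both $\mathsf h$ and $\int\chi\mathsf h\,dp$ by $Cc_*^{3-d/2}$, which is less than $\eta'/2$ for small $c_*$. All quantities are continuous in $p$, and $\mathsf h=O(1/N)$ at $p=0$. Hence \eqref{eq:boot} persists until $\chi$ reaches $c_*/\eps$, which happens before $p=2$.

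Finally, $1/\chi(p_0)=1-p_0+\int_0^{p_0}\hat Z(0)\chi^{-2}dp$. So
\[
|\theta|\lesssim\frac{\eps}{c_*}+\frac1N\int_1^{1/\eps}z^{1-d/2}\,dz ,
\]
which is (iv).\qed

\section{Field exploration and martingale identities}\label{sec:field}

\subsection{Marked components}

In Sections~\ref{sec:field}--\ref{sec:flow} we take $p=p_0+\lambda\eps$ with $\lambda\in[-1,0]$. Fix nonnegative Lipschitz functions $f_1,\dots,f_r$ on the unit torus. We call their indices \emph{colours}. Put
\[
a_c(x)=\eps^2f_c(Rx/m),\qquad\alpha_c=\sup f_c+\operatorname{Lip}f_c,\qquad\fa=\ell^d\sum_{c\ne c'}\alpha_c\alpha_{c'} .
\]
Constants in $\lesssim$ may now depend on $r$ and on an upper bound for the $\alpha_c$. We call a quantity \emph{negligible} if it is $O(\fa N^{-\delta})$.

Each retained vertex $v$ receives the mark $c$ with probability $1-e^{-a_c(x_v)}$, independently over $v$ and $c$. Let $I_v^c$ be the indicator that $v$ lies in a component carrying the mark $c$. Let $\mathsf{Sep}$ be the event that no component carries two different marks. Define
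\[
F=\p(\mathsf{Sep}),\qquad\av X=\E[X1_{\mathsf{Sep}}],\qquad A^c=\sum_vI^c_v\,\delta_{x_v},
\]
and
\[
S_c=N^{-1}D*A^c,\qquad T_c=a_c+pS_c,\qquad Y_c=Q*A^c+\alpha_cN\eps .
\]
Omitting the colour means summing over colours, as in $I_v$, $A$, $S$, $T$ and $Y$. The probability $F$ is the quantity whose convergence we will prove. Set
\[
g(T)=\frac1{1-s+se^{-T}},\qquad\psi_c=g(T)\,e^{-T}(e^{T_c}-1),\qquad\mu_v^c=I_v^c-(1-I_v)\,s\,\psi_c(x_v).
\]

\begin{lemma}\label{lem:orth}
Let $v_1,\dots,v_j$ be distinct vertices, $j\ge1$, and let $X$ be a function of the variables $I^{c'}_v$ with $c'\ne c$. Then $\av{\mu^c_{v_1}\cdots\mu^c_{v_j}X}=0$.
\end{lemma}

\begin{proof}
Condition on $\mathsf{Sep}$ and on the sets of vertices of the other colours. On those vertices $\mu^c_v=0$. Put $T'=T-T_c$. Each remaining vertex $v$ is retained independently with probability $s'_v=se^{-T'}g(T')$, evaluated at $x_v$. The edges between the remaining vertices, and their marks $c$, are unconditioned.

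We now use the first-passage description of \cite{CKL,Sellke}. Give each remaining vertex a clock $\mathsf e_v$, which is standard exponential with probability $s'_v$ and infinite otherwise. Give it also a time coordinate $t_v$, initially $0$. Call $v$ discovered if $\mathsf e_v\le t_v$. Repeatedly choose a vertex for which $t_v$ is less than
\[
a_c(x_v)+\frac pN\sum_{u\text{ discovered}}D(x_v-x_u),
\]
and raise $t_v$ to this value. The procedure stops after a bounded number of steps. By lack of memory, the final discovered set has the conditional law of $\{v:I^c_v=1\}$, and at the end $t_v=T_c(x_v)$.

Each step reveals information about one clock only, and preserves the conditional mean of
\[
1-\frac{1_{\{\mathsf e_v>t_v\}}}{1-s'_v+s'_ve^{-t_v}} .
\]
A product of these expressions over distinct vertices is therefore a martingale started at $0$. The final value of the expression is $\mu_v^c$.
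\end{proof}

For a signed measure $\pi$, write $\pi^\sharp(x)=|\pi|(x+[-1,1]^d)$. A \emph{local monomial of degree $i$} is a measure of the form $NS_{c_1}\cdots S_{c_i}\,dx$ or $S_{c_2}\cdots S_{c_i}A^{c_1}$. Let $M^c=\sum_v\mu^c_v\delta_{x_v}$.

\begin{lemma}[Equation of motion]\label{lem:eom}
On $\mathsf{Sep}$ we have
\begin{equation}\label{eq:eom}
(1-D)*A^c=M^c+\cP^c+\cR^c,
\end{equation}
where
\begin{align*}
\cP^c&=\theta D*A^c+\cQ^c+\cP_2^c, &
\cQ^c&=NS_c\big(\tfrac12S_c-S\big)dx+sS_c\,(NS\,dx-A),\\
\cR^c&=Na_c\,dx+\lambda\eps D*A^c+\cE^c, &
(\cE^c)^\sharp&\lesssim Y_c\big(\eps Y/N+(Y/N)^3\big).
\end{align*}
The term $\cP_2^c$ is a sum of local monomials containing the colour $c$. They have degree two with coefficients $O(|\theta|)$, or degree three with coefficients $O(1)$. The coefficients do not depend on $\lambda$ or on $f_1,\dots,f_r$.
\end{lemma}

\begin{proof}
By definition $A^c=M^c+\psi_c\,(N\,dx-sA)$. If $s\ge\frac12$ then $T$ is bounded by a constant, and if $s<\frac12$ then $g\le2$. In both cases $\psi_c$ has bounded derivatives of every order in $(T_1,\dots,T_r)$ on the relevant convex domain. It vanishes when $T_c=0$, and
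\[
\psi_c=T_c+\tfrac12T_c^2-(1-s)TT_c+O(T_cT^2).
\]
Expand $\psi_c$ to degree three against $N\,dx$, and to degree two against $A$. The linear term is $NT_c\,dx=Na_c\,dx+(1+\theta+\lambda\eps)D*A^c$. In all other terms, first replace each $T_{c'}$ by $p_0S_{c'}$, which changes it by $O(\eps Y_{c'}/N)$. These changes and the Taylor remainders form $\cE^c$.
\end{proof}

\subsection{Moment bounds}

\begin{lemma}\label{lem:mom}
Let $c_1,\dots,c_j$ take $q$ distinct values, forming the set $\mathsf C$. Uniformly in $x_1,\dots,x_j$,
\[
\Big\langle\prod_{i\le j}Y_{c_i}(x_i)\Big\rangle\lesssim B^{j-q}\prod_{c\in\mathsf C}(\alpha_cN\eps),
\]
with a constant depending also on $j$. Suppose further that $d=5$, that $c_1=c_2$, and that $\varphi$ is as in Proposition~\ref{prop:two}(iii) with $L\le N$. If $Y_{c_1}(x_1)$ is replaced by $(\varphi*Y_{c_1})(x_1)$, the bound improves by a factor $L^{-1/2}$.
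\end{lemma}

\begin{proof}
The conditional law of $A^c$ described in the proof of Lemma~\ref{lem:orth} is stochastically dominated by its unconditioned law. We can therefore remove the colours one at a time, and it suffices to treat $r=1$.

By the tree-graph bound, $\E\prod_i(Q*A)(x_i)$ is at most a sum over binary forests, with leaves $x_1,\dots,x_j$ and with a marked vertex at the root of each tree. Summing over that marked vertex produces the measure $N(\tau*a)\,dx\lesssim\alpha N\eps\,dx$. So a tree with one leaf contributes $O(\alpha N\eps)$.

For a larger tree, attach to the leaf $x_i$ the function $\sigma(x_i-\cdot)$. Attach to a branch point the function $\tau*(\phi\phi')$, where $\phi,\phi'$ belong to its children. The tree contributes $O(\alpha N\eps\|\phi\phi'\|_1)$, where $\phi,\phi'$ belong to the children of the first branch point. Let $\|\cdot\|_*=\|\cdot\|_2+\|\cdot\|_\infty$. Since $\sigma\lesssim Q*\sigma$, we have $\|\sigma\|_*\lesssim B^{1/2}$. Since $\tau\le\delta_0+C\sigma\,dx$, Young's inequality gives
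\[
\|\tau*(\phi\phi')\|_*\lesssim B^{1/2}\|\phi\|_*\|\phi'\|_* .
\]
So a tree with $i$ leaves contributes $O(\alpha N\eps B^{i-1})$. The constant term in $Y$ behaves like a tree with one leaf. As $N\eps\le B$, the first claim follows.

In the second claim, one leaf function has norm $O((B/L)^{1/2})$. This gives the gain for forests consisting of one tree. All other terms contain a second factor $N\eps\asymp1/N$.
\end{proof}

\subsection{Monomials and their weights}

A \emph{kernel} with $j$ legs is a function $K$ on $\Gamma^j$ which is invariant under simultaneous translations. Kernels with two legs are identified with functions of $x_1-x_2$. The \emph{mass} of $K$ is $\int K(0,x_2,\dots,x_j)\,dx_2\cdots dx_j$, and $K$ is \emph{even} if $K(-x)=K(x)$. Let $K^*(x)$ be the maximum of $|K|$ on $x+[-1,1]^{dj}$. With $\gamma=2-\delta$ and $L\in[1,\infty]$, put
\[
\|K\|_{(L)}=\int K^*(0,x_2,\dots,x_j)\Big(1+\frac{\operatorname{diam}\{0,x_2,\dots,x_j\}}L\Big)^\gamma dx_2\cdots dx_j .
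\]
For a signed measure $G$ on $\Gamma$ put $|G|_{(L)}=\int(1+|x|/L)^\gamma\,d|G|$. Convolving one leg with $G$ multiplies $\|K\|_{(L)}$ by at most $|G|_{(L)}$. Identifying two variables, or adding a variable $x'$ through a factor $D(x'-x_i)$, multiplies it by at most a constant.

Given signed measures $\pi_i$ on $\T$, lift them periodically to $\Gamma$ and let
\[
K[\pi_1,\dots,\pi_j]=\int K(x_1,\dots,x_j)\,\pi_1(dx_1)\cdots\pi_j(dx_j),
\]
where $x_1$ ranges over one period and the other variables over $\Gamma$. Then
\begin{equation}\label{eq:sharp}
\big|K[\pi_1,\dots,\pi_j]\big|\lesssim K^*[\pi_1^\sharp,\dots,\pi_j^\sharp].
\end{equation}
A \emph{monomial} of degree $j$, and its \emph{weight} at scale $L$, are
\[
\sK=N^{1-j}K[A^{c_1},\dots,A^{c_j}],\qquad w_L(\sK)=\beta^{j-2}\|K\|_{(L)} .
\]
We always require a monomial to contain at least two distinct colours. The basic example is
\[
\sD^{cc'}=N^{-1}D[A^c,A^{c'}].
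\]
The following rules are direct consequences of \eqref{eq:sharp} and Lemmas~\ref{lem:eom} and~\ref{lem:mom}. They express that, once two colours are present, each further factor $Y/N$ costs $\beta$.
\begin{enumerate}
\item[(R1)] $\av{|\sK|}\lesssim\fa\,\eps^{-1}w_\infty(\sK)$. If $\sK$ contains at least three colours, there is a further factor $\eps/\beta$.
\item[(R2)] Substituting $\cP^c$ for a leg $A^c$ gives a bounded number of monomials. Each has weight $O(\beta w_L(\sK))$ at scale $L$, and contains all the colours of $\sK$.
\item[(R3)] Substituting $\cR^c$ for a leg $A^c$ multiplies the bound in (R1) by $O(\eps)$. Substituting $\cE^c$ multiplies it by $O(\eps\beta+\beta^3)$.
\end{enumerate}
By \eqref{eq:beta}, terms of weight $\lessapprox\beta^3$ or $\lessapprox\eps\beta$ are negligible. Terms of weight $\lessapprox\beta^2$ are negligible for $d\le4$. For $d=5$ they have to be evaluated.

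\section{Reduction of monomials}\label{sec:red}

Our aim is to show that the monomials we will meet are multiples of $\sD^{cc'}$ in expectation, up to negligible errors. Such multiples can be compensated by adjusting $p$.

\subsection{Filters}

From now on the scales $L$ are powers of $4$. Fix a smooth even function $\phi$ on $\R^d$ which equals $1$ for $|k|\le\frac12$ and $0$ for $|k|\ge1$. Let $\Phi_L$ be the function on $\Gamma$ with Fourier transform $\phi(Lk)$. It is a fixed Schwartz function rescaled by $L$, so $|\Phi_L|_{(L)}\lesssim1$.

\begin{lemma}\label{lem:filter}
There is an even signed measure $G_L$ on $\Gamma$ with $(1-D)*G_L=1-\Phi_L$ and $|G_L|_{(L)}\lesssim L^2$.
\end{lemma}

\begin{proof}
Take
\[
\hat G_L=(1-\hat\Phi_1)\Big(1+\hat D+\frac{\hat D^2}\Delta\Big)+\sum_{L'<L}\frac{\hat\Phi_{L'}-\hat\Phi_{4L'}}\Delta .
\]
All derivatives of $\hat D$ are bounded in $L^2$ and in $L^\infty$. So all derivatives of $(1-\hat\Phi_1)\hat D^2/\Delta$ are bounded in $L^1$, and its inverse transform decays faster than any power. The term indexed by $L'$ is supported where $|k|\asymp1/L'$, and its derivatives of order $i$ are $O(L'^{\,2+i})$. Its inverse transform is thus $O(L'^{\,2-d}(1+|x|/L')^{-d-3})$. Now sum over $L'$.
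\end{proof}

\subsection{Kernels of mass zero}

Fix a scale $L_*\asymp\eps^{-1/4}N^{2\delta}$. By \eqref{eq:beta},
\begin{equation}\label{eq:Lstar}
L_*\le\eps^{-1/2},\qquad L_*^2\beta\lessapprox1,\qquad\eps^{-1}\beta L_*^{-\gamma}\lesssim N^{-2\delta}.
\end{equation}

\begin{lemma}\label{lem:zero}
Let $\sK$ be a monomial of degree $j\in\{2,3\}$ whose kernel is even and has mass zero. Suppose that $w:=w_1(\sK)\lesssim\beta$. Then, up to a negligible error,
\[
\av\sK=\zeta\av{\sD^{cc'}}+\sum_i\av{\sK_i},\qquad\text{where}\qquad\sum_iw_{L_*}(\sK_i)\lessapprox\beta w .
\]
The monomials $\sK_i$ have degree at most $7$ and contain all the colours of $\sK$. The first term is present only if $j=3$ and $\sK$ has exactly two colours $c,c'$. In that case $|\zeta|\lesssim N^{-1}\sum_{L\le L_*}L^{4-d}$. Neither $\zeta$ nor the kernels of the $\sK_i$ depend on $\lambda$ or on $f_1,\dots,f_r$.
\end{lemma}

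\begin{proof}
Lemma~\ref{lem:orth} applies only if all legs of one colour are treated at once. We choose a cutoff adapted to this. Let $k_1,\dots,k_j$ be the frequencies of the legs, whose sum is zero. Define the multiplier
\[
\hat\Psi_L=\prod_c\Big(1-\prod_{i:\,c_i=c}\big(1-\hat\Phi_L(k_i)\big)\Big),
\]
where $c$ ranges over the colours of $\sK$. It equals $1$ if all $|k_i|\le1/(2L)$. If it is nonzero, then each colour has a leg with $|k_i|\le1/L$. There are at least two colours and at most three legs, so in that case all $|k_i|\le2/L$. Thus $\Psi_L$ is a fixed Schwartz function on $\R^{d(j-1)}$ rescaled by $L$, and $\hat\Psi_L\hat\Psi_{4L}=\hat\Psi_{4L}$.

Put $K_1=K$ and $K_{4L}=\Psi_L*K$. Then
\begin{equation}\label{eq:dyadic}
K=K_{4L_*}+\sum_{L\le L_*}(1-\Psi_L)*K_L .
\end{equation}
Because $K$ is even and has mass zero,
\[
K_{4L}(x)=\frac12\int K(y)\big(\Psi_L(x-y)+\Psi_L(x+y)-2\Psi_L(x)\big)\,dy .
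\]
The $\|\cdot\|_{(L)}$ norm of the bracket is at most a constant times $(1\wedge|y|/L)^2(1+|y|/L)^\gamma\lesssim(|y|/L)^\gamma$. Hence
\[
\|K_L\|_{(L)}\lesssim L^{-\gamma}\|K\|_{(1)} .
\]
By (R1) and \eqref{eq:Lstar}, the first term of \eqref{eq:dyadic} contributes $O(\fa N^{-2\delta})$.

Now fix $L\le L_*$. Telescoping the product over colours writes $(1-\Psi_L)*K_L$ as a sum over $c$. The term indexed by $c$ is obtained by applying $1-\Phi_L$ to every leg of colour $c$ of a kernel $\tilde K$. Here $\tilde K$ is $K_L$ with filters applied to its other legs, so $\|\tilde K\|_{(L)}\lesssim\|K_L\|_{(L)}$. Let $K'$ be $\tilde K$ with $G_L$ applied to every leg of colour $c$. Our term is then $K'$, evaluated with $X=(1-D)*A^c$ in those legs. Write $W=\cP^c+\cR^c$, so that $X=M^c+W$.

\emph{One leg of colour $c$.} By Lemma~\ref{lem:orth} we may replace $X$ by $W$. By (R2), $\cP^c$ gives monomials of weight $O(L^{2-\gamma}\beta w)\lessapprox\beta w$. By (R3), $\cR^c$ gives $O(\fa L^\delta w)$, which is negligible after summing over $L$. In particular, this proves the lemma for $j=2$, with an error $O(\fa N^{-2\delta})$.

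\emph{Two legs of colour $c$.} Suppressing the third argument $A^{c'}$, we have
\[
K'[X,X]=K'[M^c,M^c]+K'[X,W]+K'[W,X]-K'[W,W].
\]
In the mixed terms use $G_L*X=(1-\Phi_L)*A^c$. The last three terms then give monomials of weight $O(L^{2-\gamma}\beta w(1+L^2\beta))\lessapprox\beta w$, and negligible errors as before.

By Lemma~\ref{lem:orth}, only coinciding vertices contribute to $\av{K'[M^c,M^c]}$. So we may replace $K'[M^c,M^c]$ by $K''[\sum_v(\mu_v^c)^2\delta_{x_v},A^{c'}]$, where $K''(x,z)=K'(x,x,z)$. For $L\ge16$ the frequencies of $K'$ are at most $8/L$. So $K'$ is unchanged by convolution with a fixed Schwartz function on $\R^{2d}$ rescaled by $L$. Restricting such a function to a translate of the diagonal gains a factor $L^{-d}$ in the integral. Therefore $\|K''\|_{(L)}\lesssim L^{-d}\|K'\|_{(L)}$, a bound which is trivial for $L<16$. It follows that
\[
\|K''\|_{(1)}\le L^\gamma\|K''\|_{(L)}\lesssim L^{4-d}\|K\|_{(1)} .
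\]
Since $L^{4-d}/N\lesssim\beta$, the monomial $N^{-2}K''[A^c,A^{c'}]$ has weight $O(w)$ at scale $1$. Next,
\[
\sum_v(\mu_v^c)^2\delta_{x_v}=A^c+s\psi_c^2\,(N\,dx-sA)=A^c+sNS_c^2\,dx+\cE',
\]
with $(\cE')^\sharp\lesssim Y_c(Y/N)(\beta+Y/N)$. The term $\cE'$ is negligible, and $sNS_c^2\,dx$ gives a monomial of weight $O(\beta w)$. For the term $A^c$, subtract from $K''$ its mass times $D$, and apply the case $j=2$ to the difference. The subtracted multiples of $D$ add up to $\zeta\sD^{cc'}$. There are $O(\log N)$ scales, so the total error is negligible.
\end{proof}

\subsection{Dimension five}

In the next three lemmas $d=5$. Thus $\eps\asymp N^{-2}$, $B\asymp N^\delta$ and $L_*\asymp N^{1/2+2\delta}$. For an expression $K[A^{c_1},\dots,A^{c_j}]$ with $j\le7$, let
\[
\fu=|\T|\prod_c(\alpha_cN\eps),
\]
where the product runs over its distinct colours. Here a single colour is allowed. By Lemma~\ref{lem:mom}, the expression has absolute expectation $\lessapprox\fu\|K\|_{(\infty)}$. The first lemma lowers the degree.

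\begin{lemma}\label{lem:fusion}
Suppose that exactly $i\ge2$ legs have colour $c$, and let $L\le N^{1/4}$. Then
\[
\Big|\av{K[\,\cdots]}-\sum_\pi\av{K_\pi[\,\cdots]}\Big|\lessapprox\fu\,\|K\|_{(\infty)}\big(L^{-1/2}+L^{2i}/N\big).
\]
The sum runs over the partitions $\pi$ of these $i$ legs with fewer than $i$ blocks. The kernel $K_\pi$ has one leg of colour $c$ for each block, and its other legs are those of $K$. It satisfies $\|K_\pi\|_{(L_*)}\lesssim L^{2i}\|K\|_{(L_*)}$, and it does not depend on $\lambda$, $r$ or $f_1,\dots,f_r$. For $i=2$ it is obtained by applying $G_L$ to both legs and then identifying them.
\end{lemma}

\begin{proof}
Let $K'$ be $K$ with $G_L$ applied to all $i$ legs, and let $X=(1-D)*A^c$. We display only the legs of colour $c$. The difference between $K[A^c,\dots,A^c]$ and $K'[X,\dots,X]$ is a sum of terms in which one of these legs is $\Phi_L*A^c$. By the second part of Lemma~\ref{lem:mom}, with $\varphi=|\Phi_L|$, it contributes the error $L^{-1/2}$.

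Put $M_l=\sum_v(\mu^c_v)^l\delta_{x_v}$. We have $X^\sharp\lesssim Y_c$, and
\[
(M_1-X)^\sharp\lesssim Y_c\big(\beta+Y/N+(Y/N)^3\big),\qquad(M_l-A^c)^\sharp\lesssim Y_c^2/N\quad(l\ge2).
\]
So exchanging $M_1$ with $X$, or $M_l$ with $A^c$, contributes the error $L^{2i}/N$.

Replace every $X$ by $M_1$. By Lemma~\ref{lem:orth}, the part of $K'[M_1,\dots,M_1]$ coming from $i$ distinct vertices has expectation zero. By M\"obius inversion, that part is an integer combination, over all partitions $\pi$, of the sums over tuples of vertices which are constant on the blocks of $\pi$. The partition into singletons has coefficient $1$. Thus $\av{K'[M_1,\dots,M_1]}$ is an integer combination of terms in which the legs in each block are identified, and a block of size $l$ carries $M_l$. Finally replace $M_1$ by $X$, and $M_l$ by $A^c$ for $l\ge2$.
\end{proof}

The second lemma shows that for a kernel with two legs only the mass matters. The difficulty is that \eqref{eq:eom} gains a factor $L^2/N$ at scale $L$, which is not small at $L=L_*$. We need to know that the linear and quadratic terms of $\cP^c$ almost cancel.

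\begin{lemma}\label{lem:twoleg}
Let $K$ have two legs and mass zero, and let $c\ne c'$. Then
\[
\big|\av{K[A^c,A^{c'}]}\big|\lessapprox\fu\,N^{-1/200}\|K\|_{(L_*)} .
\]
\end{lemma}

\begin{proof}
Assume that $\|K\|_{(L_*)}=1$. Choose scales $L_0\asymp N^{1/24}$, $L_1\asymp N^{1/4}$ and $L_2\asymp N^{1/2+1/200}$, and write
\[
K=K*\Phi_{L_2}+K*(1-\Phi_{L_1})+K*\Phi_{L_1}*(1-\Phi_{L_2}).
\]
Since $K$ has mass zero, $\|K*\Phi_{L_2}\|_{(\infty)}\lesssim L_*/L_2\lessapprox N^{-1/200}$. By Lemmas~\ref{lem:orth}, \ref{lem:eom} and~\ref{lem:filter}, the second term contributes $\lessapprox\fu L_1^2/N\asymp\fu N^{-1/2}$. By the same lemmas, the third contributes
\begin{equation}\label{eq:third}
\av{J\big[\cP^c+\cR^c,\ \Phi_{L_1}*A^{c'}\big]},\qquad J=K*G_{L_2},\qquad\|J\|_{(\infty)}\lesssim N^{1+1/100}.
\end{equation}
It suffices to show that \eqref{eq:third} is $\lessapprox N^{-1-1/48}$ in units of $\fu\|J\|_{(\infty)}$. All sizes in the next paragraph are in these units.

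The terms $\cP_2^c$ and $\cR^c$ are $\lessapprox N^{-2}$. So are the terms of $\cQ^c$ which contain a third colour. The terms of $\cQ^c$ which contain $c'$ are $\lessapprox N^{-1}L_1^{-1/2}$, by the second part of Lemma~\ref{lem:mom}. What remains of $\cP^c$ is
\[
\theta D*A^c+N^{-1}\Big((s-\tfrac12)(D*A^c)^2\,dx-s\,(D*A^c)\,A^c\Big).
\]
Apply Lemma~\ref{lem:fusion} with $i=2$ at scale $L_0$. With an error $\lessapprox N^{-1-1/48}$, it replaces this measure by $V*A^c$, where
\[
V=\theta D+N^{-1}\Big((s-\tfrac12)(D*G_{L_0})^2\,dx-s\,(D*G_{L_0})\,G_{L_0}\Big).
\]
We have $\int|x|\,d|V|\lessapprox L_0^5/N$. Hence $\Phi_{L_1}*V-\hat V(0)\Phi_{L_1}$ has total variation $\lessapprox L_0^5/(NL_1)\asymp N^{-1-1/24}$. It remains to prove that
\begin{equation}\label{eq:Vmass}
|\hat V(0)|\lessapprox N^{-1-1/48}.
\end{equation}

The number $\hat V(0)$ does not depend on $\lambda$ or on the marks. So take $\lambda=0$, a single colour, and $f_1\equiv\alpha$. Now $\fu=\alpha N\eps|\T|$. Take the expected total mass of both sides of \eqref{eq:eom}, and apply Lemma~\ref{lem:fusion} at scale $L_0$ as above. This gives
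\[
|\hat V(0)|\,\E A(\T)\lessapprox\fu\,N^{-1-1/48}.
\]
As $\alpha\to0$ we have $\E A(\T)\sim\alpha\eps^2N|\T|\chi=c_*\fu$. This proves \eqref{eq:Vmass}.
\end{proof}

\begin{lemma}\label{lem:marginal}
There is an absolute constant $\kappa>0$ with the following property. For each monomial $\sK$ of degree at most $7$ with exactly two colours $c,c'$, there is a number $\zeta$, independent of $\lambda$, $r$ and $f_1,\dots,f_r$, such that
\[
\big|\av\sK-\zeta\av{\sD^{cc'}}\big|\lessapprox\fa\,\eps^{-1}w_{L_*}(\sK)\,N^{-\kappa}.
\]
\end{lemma}

\begin{proof}
We show by induction on the degree $j$ that $\av{K[\,\cdots]}$ is a multiple of $\av{\sD^{cc'}}$, up to an error $\lessapprox\fu\|K\|_{(L_*)}N^{-\kappa_j}$. For $j=2$, subtract from $K$ its mass times $D$ and use Lemma~\ref{lem:twoleg}. This gives $\kappa_2=1/200$. For $j\ge3$ some colour is repeated. Apply Lemma~\ref{lem:fusion} with $L\asymp N^{\kappa_{j-1}/(4j)}$, and apply the induction hypothesis to each $K_\pi$. The relative error is $\lessapprox L^{-1/2}+L^{2j}N^{-\kappa_{j-1}}$, so we can take $\kappa_j=\kappa_{j-1}/(8j)$. Since $N^{1-j}\fu\le\fa\eps^{-1}\beta^{j-2}$, the lemma holds with $\kappa=\kappa_7$.
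\end{proof}

The constant $\kappa$ does not depend on $\delta$. For $\delta$ small enough we obtain the following in all dimensions.

\begin{corollary}\label{cor:marginal}
Let $d\le5$. Consider a sum of monomials of degree at most $7$ whose total weight at scale $L_*$ is $\lessapprox\beta^2$. Up to a negligible error, its expectation $\av\cdot$ equals $\sum_{c<c'}\zeta_{cc'}\av{\sD^{cc'}}$. The number $\zeta_{cc'}$ is determined by the kernels and colour patterns of those monomials whose colours are exactly $c$ and $c'$. It does not depend on $\lambda$, $r$ or $f_1,\dots,f_r$, and it is zero for $d\le4$.
\end{corollary}

\begin{proof}
For $d\le4$ we have $\beta^2/\eps\lessapprox\eps$, and (R1) suffices. For $d=5$ we have $\beta^2/\eps\lessapprox1$. Use Lemma~\ref{lem:marginal} for the monomials with two colours, and the factor $\eps/\beta$ in (R1) for the others.
\end{proof}

\section{Changing the range}\label{sec:flow}

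\subsection{The flow}

Let $D_0$ and $D_1$ be $(\Lambda,R)$-admissible, and let $b_t$ be the coefficient \eqref{eq:scales} of
\[
D_t=(1-t)D_0+tD_1,\qquad t\in[0,1].
\]
Assume that $b_0\le b_1$. Keep $m,n,R$ fixed, and let $s_t=s_0(b_0/b_t)^3$. By \eqref{eq:scales}, $\eps$ is then proportional to $b_t$, so $\xi$ and $\ell$ are constant. The number $N$ changes by at most a bounded factor. Denote $t$-derivatives by a dot, and put $\nu=\dot b/b=O(1)$. Then
\[
\dot\eps=\nu\eps,\qquad\dot s=-3\nu s,\qquad\dot N=-3\nu N,\qquad\dot a_c=2\nu a_c .
\]
At each $t$ we take $p=p_0+\lambda\eps$, with $p_0$ defined by Proposition~\ref{prop:two} for the model at time $t$. By the implicit function theorem, $p_0$ is smooth in $t$.

\begin{proposition}\label{prop:flow}
For fixed $\lambda\in[-1,0]$ and $f_1,\dots,f_r$ we have $|\dot F|\lesssim\fa N^{-\delta}$. If $d\le3$, then also $|\frac d{dt}(\theta/\eps)|\lesssim N^{-\delta}$.
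\end{proposition}

\subsection{Preliminary lemmas}

Let $\omega$ be the probability that at least two of $r$ independent events, with probabilities $1-e^{-T_c}$, occur.

\begin{lemma}\label{lem:russo}
We have
\begin{align*}
-\dot F={}&\frac1N\sum_{c<c'}\av{(\dot pD+p\dot D+3\nu pD)[A^c,A^{c'}]}+2\nu\sum_{c\ne c'}\av{\int a_c\,dA^{c'}}\\
&-3\nu\av{\int g(T)\,\omega\,(N\,dx-sA)}.
\end{align*}
\end{lemma}

\begin{proof}
Adding an edge destroys $\mathsf{Sep}$ exactly when its endpoints have different colours. Adding a mark $c$ destroys it exactly when the vertex has another colour. The edge rates are $pD/N$, so Russo's formula gives the first two terms.

Suppose that $v$ is not retained and that $\mathsf{Sep}$ holds. Retaining $v$ then destroys $\mathsf{Sep}$ with conditional probability $\omega(x_v)$. Now fix disjoint sets of vertices which do not contain $v$. The probability that these are the colour classes equals $1-s+se^{-T(x_v)}$ times the same probability given that $v$ is not retained. Therefore
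\[
-s\,\partial_sF=\sum_vs\av{(1-I_v)\,g(T(x_v))\,\omega(x_v)},
\]
which gives the last term.
\end{proof}

\begin{lemma}\label{lem:U}
There is an even kernel $U$ with two legs, of mass $2\nu$ and with $\|U\|_{(1)}\lesssim1$, such that
\[
\dot D+3\nu D*(1-D)=(1-D)*U .
\]
\end{lemma}

\begin{proof}
By lattice symmetry, $\hat D(k)=1-bR^{-2}|k|^2+O(|k|^4)$. So $K=\dot D+\nu D*(1-D)$, which is bounded and has bounded support, satisfies $\hat K(k)=O(|k|^4)$. Take
\[
\hat U=2\nu\hat D+\hat G_1\hat K+\sum_{L\ge1}(\hat\Phi_L-\hat\Phi_{4L})\hat K/\Delta .
\]
As in Lemma~\ref{lem:filter}, the term indexed by $L$ has inverse transform $O(L^{-2-d}(1+|x|/L)^{-d-3})$. Its $\|\cdot\|_{(1)}$ norm is $O(L^{\gamma-2})$, which is summable. All terms but the first have mass zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flow}}

\emph{Step 1: expansion.} Let $e_2,e_3$ be the elementary symmetric polynomials in $r$ variables, and put
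\[
\mathsf C(z)=\frac12\sum_{c\ne c'}z_c^2z_{c'}+2e_3(z).
\]
Write $\mathbf T=(T_c)_c$ and $\mathbf S=(S_c)_c$. We have $e^T\omega=e^T-1-\sum_c(e^{T_c}-1)$ and $g(T)e^{-T}=1-(1-s)T+O(T^2)$. Hence
\[
g(T)\,\omega=e_2(\mathbf T)-\mathsf C(\mathbf T)+sT\,e_2(\mathbf T)+(\text{terms of degree at least four}).
\]
Also $g(T)\omega$ is a sum over $c<c'$ of $T_cT_{c'}$ times a function with bounded derivatives. So every Taylor remainder contains two colours.

Expand to degree four against $N\,dx$, and to degree three against $A$. In every term except $N\int e_2(\mathbf T)\,dx$, replace $\mathbf T$ by $p_0\mathbf S$. By Lemma~\ref{lem:mom}, the errors are $O(\fa(\beta^3/\eps+\beta))$, which is negligible. Replacing $p_0$ by $1$ in the terms of degree three produces monomials of weight $O(\beta^2)$.

Let $\equiv$ denote equality of $\av\cdot$, up to negligible terms and to monomials of weight $O(\beta^2)$ at scale $1$ whose kernels do not depend on $\lambda$ or on $f_1,\dots,f_r$. Put $\mathsf A=\sum_{c\ne c'}\int a_c\,dA^{c'}$. We have $\av{\mathsf A}\lesssim\fa$, and $a_c$ has Lipschitz constant $O(\alpha_c\eps^{5/2})$. Thus, in $\mathsf A$, replacing $a_c$ by $pD*a_c$, or $2\nu a_c$ by $U*a_c$, has a negligible effect. The terms $N\int a_ca_{c'}\,dx=O(\fa\eps)$ are negligible too. We obtain
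\begin{equation}\label{eq:sterm}
\int g(T)\,\omega\,(N\,dx-sA)\equiv\frac{p^2}N\sum_{c<c'}(D*D)[A^c,A^{c'}]+\mathsf A+\mathsf B,
\end{equation}
where
\[
\mathsf B=-N\int\mathsf C(\mathbf S)\,dx+s\int e_2(\mathbf S)\,(NS\,dx-A).
\]

Put $\vartheta=p-1=\theta+\lambda\eps$, and insert \eqref{eq:sterm} into Lemma~\ref{lem:russo}. The resulting kernel with two legs is
\[
(1-D)*U+\dot pD+\vartheta\big(\dot D+3\nu D-6\nu D*D\big)-3\nu\vartheta^2D*D .
\]
Its last term is $\equiv0$, because $\vartheta^2=\theta^2+O(\eps\beta)$. In the first term we let $1-D$ act on each of the two legs with weight $\frac12$. By Lemmas~\ref{lem:orth} and~\ref{lem:eom},
\begin{align*}
\frac1N\sum_{c<c'}\big((1-D)*U\big)[A^c,A^{c'}]&\equiv\frac1{2N}\sum_{c\ne c'}U[\cP^c+\cR^c,A^{c'}]\\
&\equiv\nu\mathsf A+\frac\vartheta N\sum_{c<c'}(U*D)[A^c,A^{c'}]+\frac1{2N}\sum_{c\ne c'}U[\cQ^c,A^{c'}].
\end{align*}

\emph{Step 2: three cancellations.} First, the total coefficient of $\mathsf A$ in $-\dot F$ is $2\nu-3\nu+\nu=0$.

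Second, the terms of degree three are
\begin{equation}\label{eq:cubic}
\frac1{2N}\sum_{c\ne c'}U[\cQ^c,A^{c'}]-3\nu\mathsf B .
\end{equation}
Collect them into one monomial for each multiset of three colours. Each has an even kernel and weight $O(\beta)$ at scale $1$. To compute the masses, evaluate \eqref{eq:cubic} at $A^c=Nz_c\,dx$ with constants $z_c$. The terms containing $NS\,dx-A$ vanish. What is left is $\nu N|\T|$ times
\[
\sum_{c\ne c'}z_cz_{c'}\Big(\frac{z_c}2-\sum_{c''}z_{c''}\Big)+3\,\mathsf C(z).
\]
This polynomial is zero, because $e_2(z)\sum_cz_c=\sum_{c\ne c'}z_c^2z_{c'}+3e_3(z)$. So all these kernels have mass zero.

Third, since $\dot p=\dot\theta+\nu\lambda\eps$, the remaining kernel with two legs is
\[
(\dot\theta-\nu\theta)D+(\theta+\lambda\eps)K,\qquad K=\dot D+4\nu D-6\nu D*D+U*D .
\]
The kernel $K$ is even, has mass zero, and satisfies $\|K\|_{(1)}\lesssim1$.

Apply Lemma~\ref{lem:zero} to \eqref{eq:cubic}, to $\theta K$ and to $\eps K$. The kernel $\eps K$ yields monomials of weight $\lessapprox\eps\beta$, so the term containing $\lambda$ is negligible. All other new monomials have total weight $\lessapprox\beta^2$. Apply Corollary~\ref{cor:marginal} to them, and to the monomials set aside in Step 1. We conclude that
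\begin{equation}\label{eq:almost}
-\dot F=(\dot\theta-\nu\theta+\zeta)\sum_{c<c'}\av{\sD^{cc'}}+O(\fa N^{-\delta}).
\end{equation}
The number $\zeta$ does not depend on $\lambda$ or on $f_1,\dots,f_r$. It is also the same for all pairs of colours and all $r$. Indeed, no step removes a colour from a term, and the terms containing only $c<c'$ are treated exactly as the terms containing only $1,2$ when $r=2$.

\emph{Step 3: the coefficient is small.} We do not need to compute $\zeta$. Apply \eqref{eq:almost} with $r=2$, $\lambda=0$ and $f_1=f_2\equiv\alpha$. The graph is finite, so $F$ is smooth in all its parameters. By \eqref{eq:posdef}, as $\alpha\to0$,
\[
1-F=\alpha^2\ell^d\eps\chi+O(\alpha^3).
\]
Along the flow $\eps\chi=c_*$, so $\dot F=O(\alpha^3)$. On the other hand,
\[
\av{\sD^{12}}=-\partial_pF=\alpha^2\ell^d\eps\,\partial_p\chi+O(\alpha^3),
\]
and $\eps\,\partial_p\chi\ge c_*^2/(2\eps)$ by Proposition~\ref{prop:two}(i). Divide \eqref{eq:almost} by $\alpha^2\ell^d$ and let $\alpha\to0$, with the model fixed. This gives
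\begin{equation}\label{eq:coef}
|\dot\theta-\nu\theta+\zeta|\lesssim\eps N^{-\delta}.
\end{equation}
For general marks, (R1) gives $\av{\sD^{cc'}}\lesssim\fa/\eps$. So \eqref{eq:almost} and \eqref{eq:coef} prove the first claim.

If $d\le3$, only Lemma~\ref{lem:zero} contributes to $\zeta$. Hence $|\zeta|\lesssim L_*^{4-d}/N\asymp\eps(L_*\eps^{1/2})^{4-d}\lesssim\eps N^{-\delta}$. As $\frac d{dt}(\theta/\eps)=(\dot\theta-\nu\theta)/\eps$, the second claim follows from \eqref{eq:coef}.\qed

\section{Proofs of the main results}\label{sec:proofs}

We return to the original model, with $s=1$. Consider an admissible sequence with constant $\Lambda_0$ and with $m/\xi\to\ell$. We apply the previous sections with a constant $\Lambda$ which is large in terms of $\Lambda_0,d,\ell$. For now we centre the window at $p_0$, and write $F_N(\lambda)$ for $F$ at $p=p_0+\lambda\eps$.

\subsection{Convergence of the separation probabilities}

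\begin{lemma}\label{lem:cauchy}
For $\lambda\in[-1,0]$, $F_N(\lambda)$ converges to a limit which depends only on $d,\ell,c_*,\lambda$ and $f_1,\dots,f_r$. If $d\le3$, then $\theta/\eps$ converges to a limit which depends only on $d,\ell,c_*$.
\end{lemma}

\begin{proof}
Let $D^{(\rho)}$ be uniform on $\{-\rho,\dots,\rho\}^d$. Its coefficient $b$ is $\rho(\rho+1)/6$. Fix a small $u>0$. Since $\xi/R\to\infty$, we can choose integers
\[
\lceil3\Lambda_0R\rceil=\rho_1<\dots<\rho_J=\lfloor u\xi\rfloor,\qquad2\le\rho_{i+1}/\rho_i\le4 .
\]
Run the flow of Section~\ref{sec:flow} from $D$ to $D^{(\rho_1)}$. Then run it from each $D^{(\rho_i)}$ to $D^{(\rho_{i+1})}$, with $\rho_i$ in the role of $R$. The length $\xi$ never changes. In the step starting from $D^{(\rho_i)}$ we have $\eps\asymp(\rho_i/\xi)^2$, and hence $N\asymp(\xi/\rho_i)^{6-d}$. This is large if $u$ is small. By Proposition~\ref{prop:flow}, the total change of $F$ is $O(u^\delta)$. For $d\le3$ the same holds for $\theta/\eps$.

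Now move along the admissible sequence with $u$ fixed, and measure lengths in units of $\xi$. In the final model $\eps\to\eps_u:=u^2/6$, and $ns=\eps^{-3}\xi^{-d}\to0$. So its retained vertices converge to a Poisson process of intensity $\eps_u^{-3}$ on the torus of side $\ell$. In the limit, two points at sup-distance at most $u$ are joined with probability $1-\exp(-p\eps_u^3(2u)^{-d})$.

The number of retained vertices has bounded moments. Therefore $\chi$ and $F$ for the final model converge, locally uniformly in $p$, to their counterparts for this finite Poisson graph. The limiting $\chi$ is strictly increasing, so $p_0$ converges too. Thus $F$ for the final model has a limit $F^{(u)}$, which depends only on $u$ and on the parameters listed in the lemma. We have shown that $\limsup_N|F_N(\lambda)-F^{(u)}|\lesssim u^\delta$. Letting $u\to0$ proves the first claim, and the second is proved in the same way.
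\end{proof}

\begin{lemma}\label{lem:vitali}
$F_N(\lambda)$ converges locally uniformly in $\lambda\in\R$. The limit depends only on the parameters listed in Lemma~\ref{lem:cauchy}.
\end{lemma}

\begin{proof}
Assume first that $f_r\ge h>0$. Let $A'$ be the set of vertices with a colour other than $r$. Then
\[
F=\E\Big[1_{\{\text{colours }1,\dots,r-1\text{ are separated}\}}\exp\Big(-\sum_{v\in A'}a_r(x_v)\Big)\Big].
\]
Reveal the marks $1,\dots,r-1$. Explore the marked components one at a time, testing only edges which lead to undiscovered vertices. At most $|A'|$ of the tested edges are open. This writes $F$ as a sum over exploration histories. A tested edge of rate $pJ$ contributes a factor $e^{-pJ}$ if it is closed, and $1-e^{-pJ}$ if it is open.

Let $p=x+iy$ with $x\ge\frac12$. Then $|e^{-pJ}|=e^{-xJ}$, and
\[
|1-e^{-pJ}|=\Big|p\int_0^Je^{-pz}dz\Big|\le\frac{|p|}x(1-e^{-xJ})\le e^{2y^2}(1-e^{-xJ}).
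\]
So the modulus of the weight of a history is at most $e^{2y^2|A'|}$ times its probability at parameter $x$. If $2y^2\le h\eps^2$, this factor is absorbed by $\exp(-\sum_{A'}a_r)$. Hence the entire functions $F_N(\lambda)$ are eventually bounded by $1$ on each compact subset of the strip $|\operatorname{Im}\lambda|<\sqrt{h/2}$. They converge on $[-1,0]$, so Vitali's theorem gives locally uniform convergence in the strip.

In general, add a colour with $f_{r+1}\equiv h$. This changes $F$ by at most $\E[1\wedge Ch\sum_{\cC}\eps^4|\cC|^2]$. By Lemma~\ref{lem:tight} below and monotonicity in $\lambda$, this tends to $0$ with $h$, uniformly in large $N$ and in $\lambda$ bounded above.
\end{proof}

\subsection{Tightness and identification}

The next proof uses the relative entropy comparison of \cite{DM,H22}.

\begin{lemma}\label{lem:tight}
For each $\lambda\in\R$, the sequence $\mathbf X_N(p_0+\lambda\eps)$ is tight in $\mathcal X$.
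\end{lemma}

\begin{proof}
Constants in this proof may depend on $\lambda$ and $\ell$. We first show that, at $p=p_0+|\lambda|\eps$,
\begin{equation}\label{eq:tail}
\p_p(|\cC(o)|\ge j)\lesssim j^{-1/2},\qquad1\le j\le\eps^{-2}.
\end{equation}
We may assume that $c_*\sqrt j\ge2$. Choose $p'\le p_0$ with $\chi(p')=c_*\sqrt j$. Then $p-p'\lesssim j^{-1/2}$, by Proposition~\ref{prop:two}(i). Also $\p_{p'}(|\cC(o)|\ge j)\le j^{-1/2}$, by Markov's inequality.

Explore $\cC(o)$ until it is exhausted or $j$ vertices have been found. The edges at one vertex have total rate at most $p'$ under $\p_{p'}$, and contribute $O((p-p')^2)$ to the relative entropy with respect to $\p_p$. By the chain rule, the relative entropy of the exploration is $O((p-p')^2\chi(p'))=O(j^{-1/2})$. Relative entropy bounds $(\sqrt{\p_p(E)}-\sqrt{\p_{p'}(E)})^2$ for each event $E$ determined by the exploration. This proves \eqref{eq:tail}.

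There are $O(\eps^{-3})$ vertices. So \eqref{eq:tail} gives, for $0<z\le1$,
\[
\E\sum_{x\in\mathbf X_N}|x|^21_{\{|x|\le z\}}\lesssim z^{1/2},\qquad\E\sum_{x\in\mathbf X_N}|x|\,1_{\{|x|>z\}}\lesssim z^{-1/2}.
\]
Measures on the torus with mass in $[z,1/z]$ form a compact set, so these bounds imply tightness.
\end{proof}

For a finite measure $x$ on the unit torus, let $\varpi_f(x)$ be the probability that at most one of $r$ independent events, with probabilities $1-e^{-x(f_c)}$, occurs. Then
\[
F=\E\prod_{x\in\mathbf X_N}\varpi_f(x).
\]
The function $|x|^{-2}\log\varpi_f(x)$ is bounded and continuous on nonzero measures. So the product is a bounded continuous function on $\mathcal X$.

\begin{lemma}\label{lem:ident}
The law of a random element $\{X_i\}$ of $\mathcal X$ is determined by the numbers $\E\prod_i\varpi_f(X_i)$, as $f$ ranges over all finite families of nonnegative Lipschitz functions.
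\end{lemma}

\begin{proof}
Give $X_i$ the colour $c$ with probability $1-e^{-X_i(f_c)}$, independently. Let $\Pi$ be the finest partition of the colours for which the colours of each $X_i$ lie in one block. The probability that $\Pi$ refines a given partition $\pi$ is one of the given numbers, namely the one for the sums of the $f_c$ over the blocks of $\pi$. So the law of $\Pi$ is determined.

Let $\phi_1,\dots,\phi_j$ be a Lipschitz partition of unity, and let $K>0$. For each $l\le j$ take $M$ colours of type $l$, all with the function $K\phi_l/M$. Given $\{X_i\}$, the expected number of indices $i>i_0$ with at least two colours is at most $K^2\sum_{i>i_0}|X_i|^2$. So the number of $X_i$ with at least two colours is tight as $M\to\infty$. With probability tending to one, their sets of colours are disjoint, and are then exactly the blocks of $\Pi$ of size at least two.

Count the colours of each type in these blocks, and let $M\to\infty$. We find that the law of the following multiset is determined. For each $i$ take a vector of independent Poisson variables with means $KX_i(\phi_l)$, $l\le j$, and keep the vectors whose sum is at least two.

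Divide these vectors by $K$ and let $K\to\infty$. For $zK\ge2$, the $i$th vector has sum at least $zK$ with probability at most $2|X_i|^2/z^2$. So the law of large numbers shows that, away from the origin, the rescaled multiset converges to $\{(X_i(\phi_l))_{l\le j}\}_i$. Refining the partition of unity recovers the law of $\{X_i\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemmas~\ref{lem:vitali}--\ref{lem:ident}, $\mathbf X_N(p_0+\lambda\eps)$ converges in distribution for every $\lambda$. The limit depends only on $d,\ell,c_*,\lambda$.

It remains to remove the dependence on $c_*$. Define $\mathbf X^{d,\ell}$ using one reference sequence and one permitted value of $c_*$. Given another admissible sequence, choose $c_*'\le c_*$ which is permitted for both sequences. With the centring determined by $c_*'$, the two sequences have the same limits. By Proposition~\ref{prop:two}(i), the two centrings of the reference sequence differ by $O(\eps)$. Along a subsequence their difference, divided by $\eps$, converges. The convergence in Lemma~\ref{lem:vitali} is locally uniform, so the two limiting families differ by a translation of $\lambda$. We absorb this translation into $p_N$.

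For $d=4,5$ the bounds in \eqref{eq:centre} follow from Proposition~\ref{prop:two}(iv). For $d\le3$, Lemma~\ref{lem:cauchy} shows that $(p_0-1)/\eps$ has the same limit for any two sequences with a common $c_*$. So, after one translation of the family $\mathbf X^{d,\ell}$, we can take $p_N=1$ for all sequences.\qed

\subsection{Proof of Proposition \ref{prop:rank}}

A translation of $\lambda$ does not affect the statement, so we centre at $p_0$ and take $\lambda\le0$. The BK and tree-graph inequalities give
\[
\E\Big(\sum_{\cC}\eps^4|\cC|^2\Big)^2\lesssim\ell^d(\eps\chi)^5+(\ell^d\eps\chi)^2 ,
\]
which is bounded. By uniform integrability and \eqref{eq:posdef}, $\Sigma(\lambda,q)$ is the limit of $\ell^d\eps\hat\tau(k)$ at $k=2\pi qR/m$. Here $\Delta(k)\asymp\eps|q|^2/\ell^2$ for large $N$. By Proposition~\ref{prop:two}(i),
\[
c_*^{-1}+|\lambda|/2\le(\eps\chi)^{-1}\le c_*^{-1}+|\lambda| .
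\]
The claims now follow from Proposition~\ref{prop:two}(ii).\qed

\subsection{Proof of Theorem \ref{thm:Zd}}

\emph{Convergence.} For any of our models put $\Theta=\eps^{-1}\E[1-e^{-h\eps^2|\cC(o)|}]$, with $o$ conditioned to be retained. On a finite torus take $f_1\equiv\alpha$ and $f_2\equiv h$. Then $1-F=\alpha\ell^d\Theta+O(\alpha^2)$ as $\alpha\to0$, and $\fa=2\alpha h\ell^d$. So Proposition~\ref{prop:flow} gives $|\dot\Theta|\lesssim N^{-\delta}$ for $\lambda\in[-1,0]$, uniformly in $m$.

Integrate this bound along the flow, and let $m\to\infty$ with the other parameters fixed. The tree-graph bound $\E|\cC(o)|^2\le\chi^3$ makes $|\cC(o)|$ uniformly integrable at $p_0$. By local convergence, each limit point of $p_0$ solves $\chi(p)=c_*/\eps$ on $\Z^d$. This equation has at most one solution, so $p_0$ converges to it, and $\Theta$ converges as well. The integrated bounds for $\Theta$, and for $\theta/\eps$ when $d\le3$, therefore hold on $\Z^d$.

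Now repeat the proof of Lemma~\ref{lem:cauchy}. The final model converges locally to the Poisson graph on $\R^d$ described there. The argument just given shows that its $p_0$ and $\Theta$ converge. Hence $\Theta_N(\lambda,h)$, the value of $\Theta$ for the original sequence, converges for $\lambda\in[-1,0]$.

Write $\E e^{-h\eps^2|\cC(o)|}$ as a sum over finite exploration histories. The estimate in the proof of Lemma~\ref{lem:vitali} shows that it is analytic, with modulus at most $1$, where $|\operatorname{Im}\lambda|<\sqrt{h/2}$ and $\operatorname{Re}p>\frac12$. So $\Theta_N(\cdot,h)$ has nonnegative real part there. Also $0\le\Theta_N(0,h)\le hc_*$. These functions therefore form a normal family, and Vitali's theorem gives an analytic limit for all real $\lambda$. The dependence on $c_*$ is removed, and \eqref{eq:centre} is obtained, as in the proof of Theorem~\ref{thm:main}.

\emph{The limit is not \eqref{eq:meanfield}.} We use the following theorem of Hutchcroft \cite[Theorem~2.2]{H21}, in the manner of his hyperscaling inequality. Consider Bernoulli bond percolation on a countable weighted graph, and let $W$ be a finite set of vertices. Let $M$ be the least integer with $\p(\max_\cC|\cC\cap W|\ge M)\le e^{-1}$. There are universal constants $C,c>0$ such that
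\begin{equation}\label{eq:hutch}
\p(|\cC(o)\cap W|\ge y)\le Ce^{-cy/M}\,\p(|\cC(o)\cap W|\ge M),\qquad y\ge M .
\end{equation}

Centre the window at $p_0$, and suppose that the limit equals \eqref{eq:meanfield}. Since $hc_*-h^2c_*^3/2\le\Theta_N(0,h)\le hc_*$, we must have $\lambda_c=1/c_*$. Fix a large $z$, and take $\lambda=\lambda_c-1/z$. At this parameter \eqref{eq:meanfield} equals
\[
\int_0^\infty(1-e^{-hx})\,(2\pi)^{-1/2}x^{-3/2}e^{-x/(2z^2)}\,dx .
\]
By the continuity theorem for Laplace transforms,
\begin{equation}\label{eq:lower}
\liminf_N\eps^{-1}\p\big(|\cC(o)|\ge2y\big)\gtrsim1/z,\qquad y:=z^2\eps^{-2}.
\end{equation}

We contradict this. Decompose an open path at the edges added between $p_0$ and $p$. The BK inequality gives
\[
\tau_p\le\sum_{i\ge0}(\lambda\eps)^i\,(\tau_{p_0}*D)^{*i}*\tau_{p_0}.
\]
The masses of successive terms have ratio $\lambda c_*=1-c_*/z$. By Fatou's lemma, the second moment bound in Proposition~\ref{prop:two}(ii) holds on $\Z^d$ at $p_0$. It follows that
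\[
\chi(p)\le z/\eps,\qquad\int|x|^2d\tau_p\lesssim z^2/\eps^2 .
\]
Let $W=\{v:|x_v|\le K\sqrt{z/\eps}\}$, with $K\ge1$. By Markov's inequality,
\[
\p(|\cC(o)\setminus W|\ge y)\lesssim\eps K^{-2}z^{-1}.
\]
We have $|W|\lesssim K^dz^{d/2}\eps^{-3}$ and $\E\sum_\cC|\cC\cap W|^2\le|W|\chi$. As $d\le5$, this gives $M\lesssim K^{d/2}z^{7/4}\eps^{-2}$, which is less than $y$ for large $z$. By \eqref{eq:hutch},
\[
\p(|\cC(o)\cap W|\ge y)\lesssim\Big(\frac My\Big)^2\frac\chi M\lesssim\eps K^{d/2}z^{-5/4}.
\]
So the left side of \eqref{eq:lower} is $O\big((K^{-2}+K^{d/2}z^{-1/4})/z\big)$. Taking first $K$ and then $z$ large gives a contradiction.\qed

\end{document}
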